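# Uniform resolvent estimates, smoothing effects and Reeb dynamics on asymptotically Heisenberg manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the geometric condition under which uniform resolvent estimates for the Heisenberg sublaplacian survive a change of the sub-Riemannian structure. Consider a contact manifold asymptotic to $\mathbb H^d$, with a compatible metric (in dimension three, any metric). If neither the geodesic flow nor the Reeb flow has a trapped orbit, the sublaplacian has finitely many eigenvalues. On its continuous subspace it then satisfies, at all energies, a uniform resolvent estimate in endpoint Agmon–Hörmander norms and a half-derivative smoothing estimate. Conversely, these conclusions imply that both flows are non-trapping. One trapped Reeb orbit forces at least logarithmic growth of the resolvent, and this can happen while every geodesic escapes. In particular, a uniform resolvent bound forces the manifold to be diffeomorphic to $\mathbb R^{2d+1}$. We deduce global Kato smoothing and spectral stability under complex potentials.

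## 1. Introduction

Resolvent bounds that are uniform in the spectral parameter control local decay for the Schrödinger equation and the stability of the spectrum. For the Euclidean Laplacian they go back to Kato and Yajima [Ka, KY]. When the metric is changed on a compact set, their high-energy form is decided by classical dynamics. The bound

$$\|\chi(-\Delta_g-\sigma)^{-1}\chi\|\lesssim|\sigma|^{-1/2},\qquad \operatorname{Re}\sigma\gg1,$$

holds for all cutoffs $\chi$ exactly when no geodesic is trapped [GM, Wa]. Doi [Do] showed that the same condition characterizes local smoothing.

The Heisenberg group behaves differently. Bahouri, Gérard and Xu [BGX] found solutions of its Schrödinger equation which travel in the vertical direction at a speed independent of their frequency. Because of them, the cut-off resolvent does not decay at high energy. Fanelli, Mizutani, Roncal and Schiavone [FMRS2] proved that it is nevertheless uniformly bounded, and deduced smoothing effects and stability under small potentials. Their proof depends on the exact homogeneity of the operator under dilations.

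This paper asks which sub-Riemannian geometries have such estimates. The flat bound does not answer this by perturbation. A change of metric, however small, costs two horizontal derivatives, and a large potential does not become negligible at high energy.

The answer involves two flows. The vertical motion found in [BGX] is, on a contact manifold, motion along the Reeb field. We prove that the estimates hold if and only if **both the geodesic flow and the Reeb flow are non-trapping**. The second condition does not follow from the first.

## 2. Main results

On $\mathbb H^d$ we use coordinates $(z,t)$, $z=(x,y)\in\mathbb R^{2d}$, and set

$$X_j=\partial_{x_j}+2y_j\partial_t,\qquad X_{d+j}=\partial_{y_j}-2x_j\partial_t,\qquad \alpha_0=dt+2(x\cdot dy-y\cdot dx).$$

The Korányi norm is $\varrho=(|z|^4+t^2)^{1/4}$. The dilations $\delta_r(z,t)=(rz,r^2t)$ are generated by $\mathcal A=z\cdot\partial_z+2t\partial_t$. We write $a\in\mathcal O$ if $a\circ\delta_r\to0$ in $C^\infty(\{1\le\varrho\le2\})$ as $r\to\infty$. No rate is required.

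Let $M$ be a connected manifold of dimension $2d+1$, $d\ge1$, with a contact form $\alpha$ and a smooth positive density $\mu$. Let $g$ be a metric on $\mathcal D=\ker\alpha$ which is *compatible*, that is,

$$d\alpha(v,w)=4g(Jv,w)\quad\text{on }\mathcal D,\qquad J^2=-\mathrm{Id}.\tag{2.1}$$

For $d=1$, every metric on $\mathcal D$ satisfies (2.1) after $\alpha$ is multiplied by a positive function. In all dimensions, (2.1) covers the Levi metrics of strictly pseudoconvex CR manifolds. Let $\nabla_H$ be the horizontal gradient and $\mathcal L=\nabla_H^*\nabla_H$ the sublaplacian on $L^2(M,\mu)$.

We assume that $M$ is *asymptotically Heisenberg*. This means that $M$ is the union of a compact part and one end, identified with $\{\varrho>1\}$, on which

$$\alpha=F^{-1}\alpha_0,\qquad |\nabla_Hu|^2=\sum g^{jk}X_ju\,\overline{X_ku},\qquad d\mu=m\,dz\,dt,\qquad F-1,\ g^{jk}-\delta_{jk},\ m-1\in\mathcal O.\tag{2.2}$$

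Fix a smooth proper function $\rho\ge1$ on $M$, equal to $\varrho$ where $\varrho\ge2$ and less than $2$ elsewhere.

We study $\mathcal H=\mathcal L+V$, where $V$ is smooth and real, $\rho^2V\in\mathcal O$, and

$$\int V_-|u|^2\,d\mu\le a\int|\nabla_Hu|^2\,d\mu\quad\text{for some }a<1\text{ and all }u\in C_c^\infty(M).\tag{2.3}$$

The positive part of $V$ may be arbitrarily large. The operator $\mathcal H$ is essentially self-adjoint on $C_c^\infty(M)$, and $P_c$ denotes the projection onto its continuous subspace.

The *Reeb field* $T$ is defined by $\alpha(T)=1$ and $d\alpha(T,\cdot)=0$. Let $p$ be the principal symbol of $\mathcal L$. *Geodesics* are the projections to $M$ of the Hamiltonian trajectories of $p$ in $S=\{p=1\}$. A geodesic or a Reeb orbit is *trapped* if it does not tend to infinity in $M$ as time tends to $+\infty$. We call $M$ **non-trapping** if no geodesic and no Reeb orbit is trapped.

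Finally, let $\Omega_j=\{2^j\le\rho<2^{j+1}\}$ for $j\ge0$. Following [AH], with the powers adapted to $\mathbb H^d$, we set

$$\|\varphi\|_{\mathcal X}=\sum_j2^j\|\varphi\|_{L^2(\Omega_j)},\qquad \|u\|_{\mathcal X^*}=\sup_j2^{-j}\|u\|_{L^2(\Omega_j)}.$$

We also write $[\varphi]=\|\varphi\|^{1/2}\|\varphi\|_{H^1}^{1/2}$, where $H^1$ is the *ordinary* Sobolev space of any fixed Riemannian metric.

**Theorem 2.1 (Resolvent estimates).** *Suppose that $M$ is non-trapping. Then $\mathcal H$ has finitely many eigenvalues, counted with multiplicity, and no singular continuous spectrum. Moreover,*

$$\sup_{\sigma\in\mathbb C\setminus\mathbb R}\|(\mathcal H-\sigma)^{-1}P_c\|_{\mathcal X\to\mathcal X^*}<\infty.\tag{2.4}$$

*For every open $U\Subset M$, all $\varphi_1,\varphi_2\in H^1$ vanishing outside $U$, and all $\sigma\in\mathbb C\setminus\mathbb R$,*

$$|\langle(\mathcal H-\sigma)^{-1}P_c\varphi_1,\varphi_2\rangle|\le C_U|\sigma|^{-1}[\varphi_1][\varphi_2].\tag{2.5}$$

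Estimate (2.5) is the gain of half a derivative on each side, in Besov form. At frequency $|\sigma|^{1/2}$ it gives the Riemannian bound $|\sigma|^{-1/2}$. At frequency $|\sigma|$, where the waves of [BGX] live, it gives a bound of order one.

**Theorem 2.2 (Necessity of non-trapping).**

(i) *If a Reeb orbit is trapped, there are $\chi\in C_c^\infty(M)$ and $c>0$ such that, for every $E_0>0$ and all sufficiently large $E$,*

$$\sup_{E_0\le\operatorname{Re}\sigma\le E,\ \operatorname{Im}\sigma\ne0}\|\chi(\mathcal H-\sigma)^{-1}\chi\|\ge c\log E.\tag{2.6}$$

(ii) *Suppose that no Reeb orbit is trapped. If, for every $U$, estimate (2.5) holds without $P_c$ for $\operatorname{Re}\sigma$ large, then no geodesic is trapped.*

*Consequently, the conclusions of Theorem 2.1 hold if and only if $M$ is non-trapping.*

**Theorem 2.3 (Rigidity).** *Suppose that, for every $\chi\in C_c^\infty(M)$, the operator $\chi(\mathcal H-\sigma)^{-1}\chi$ is uniformly bounded for non-real $\sigma$ with large real part. Then $M$ is diffeomorphic to $\mathbb R^{2d+1}$. If in addition $\alpha=\alpha_0$ near infinity, there is a diffeomorphism $\Psi:\mathbb H^d\to M$ with $\Psi^*\alpha=\alpha_0$.*

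**Remark 2.4.** The two non-trapping conditions are independent; see Appendix B. For Riemannian metrics, a thin hyperbolic trapped set costs only a logarithm against $|\sigma|^{-1/2}$ [NZ], so the cut-off resolvent remains bounded. Here any trapped Reeb orbit, however unstable, destroys boundedness.

**Remark 2.5.** Let $M=\mathbb R^3$ and $\alpha=\alpha_0$ near infinity. By Eliashberg and Hofer [EH], a trapped Reeb orbit implies a closed one. So if all geodesics escape, the conclusions of Theorem 2.1 hold *exactly when there is no closed Reeb orbit*. For $d\ge2$, the examples of [GRZ] show that (2.6) can occur without closed Reeb orbits.

### 2.1. Smoothing effect and spectral stability

For a measurable function $W$, put $\|W\|_*=\sum_j4^j\sup_{\Omega_j}|W|$.

**Theorem 2.6 (Smoothing estimates).** *Let $M$ be non-trapping and let $w$ be real with $\|w^2\|_*<\infty$, for instance $w=\rho^{-1-\varepsilon}$. Then*

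$$\|we^{-i\tau\mathcal H}P_cu_0\|_{L^2(\mathbb R\times M)}\lesssim\|u_0\|,\qquad \Big\|w\int_0^\tau e^{-i(\tau-r)\mathcal H}P_c\,w\Phi(r)\,dr\Big\|_{L^2(\mathbb R\times M)}\lesssim\|\Phi\|_{L^2(\mathbb R\times M)}.$$

*Suppose also that $G^*$ maps $L^2$ to functions vanishing outside $U\Subset M$, with $\|G^*\|\le1$ and $\|G^*\|_{L^2\to H^1}\le h^{-1}$. Then*

$$\|G\mathcal H^{1/2}e^{-i\tau\mathcal H}P_cu_0\|_{L^2(\mathbb R\times M)}\le C_Uh^{-1/2}\|u_0\|.$$

*Proof.* Multiplication by $w$ maps $L^2$ to $\mathcal X$. Thus the first two estimates follow from (2.4) and Kato's theory [Ka, DA]. By (2.5) and Stone's formula, $\|G\mathcal HP_c\mathbf 1_I(\mathcal H)G^*\|\le C_U|I|/h$ for every bounded interval $I$. This is Kato's criterion for the last estimate [RS, Theorem XIII.25]. ∎

The choice $\varepsilon=0$ fails already on $\mathbb H^d$. This follows from the waves of [BGX], since $\int\rho^{-2}dt=\infty$.

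**Theorem 2.7 (Spectral stability).** *Let $M$ be non-trapping. There is $\varepsilon_0>0$ such that, for complex-valued $W$ with $\|W\|_*\le\varepsilon_0$, every eigenvalue of $\mathcal H+W$ lies within $2\|W\|_*$ of an eigenvalue of $\mathcal H$. In particular, if $\mathcal H$ has no eigenvalues, neither has $\mathcal H+W$.*

*Proof.* Let $(\mathcal H+W)u=\sigma u$ with $u\ne0$, and suppose that $\delta=\operatorname{dist}(\sigma,\sigma_p(\mathcal H))\in(0,\infty]$. Then $u=-\lim_{\eta\searrow0}(\mathcal H-\sigma-i\eta)^{-1}Wu$ in $L^2$. With $C_0$ the supremum in (2.4), this gives

$$\|u\|_{\mathcal X^*}\le(C_0+\delta^{-1})\|Wu\|_{\mathcal X}\le(C_0+\delta^{-1})\|W\|_*\|u\|_{\mathcal X^*}.$$

Take $\varepsilon_0=1/(2C_0)$. ∎

### 2.2. Known results

The uniform estimates of Măntoiu [Ma] and of [FMRS1, FMRS2] concern invariant operators on groups. On $\mathbb H^d$, estimate (2.4) covers the weight $w_1=|z|\langle z\rangle^{-1}\langle\varrho\rangle^{-2}$ of [FMRS2], though not their other weights. We know of no earlier uniform resolvent estimate for a sublaplacian whose principal part is a non-invariant perturbation of these.

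The role of the Reeb flow at high frequency is known from other problems. Building on Melrose's normal form [Me], Colin de Verdière, Hillairet and Trélat [CHT] split quantum limits on closed contact three-manifolds into a geodesic-invariant part and a Reeb-invariant part. Arnaiz and Rivière [AR] refined this in a model case by a direct normal form. Lemma 3.2 is a first step of such a normal form. Vertical propagation also governs the observability results of [BS, FL].

We borrow three further ideas. Quantizing an escape function to obtain a conjugate operator is due to Gérard and Martinez [GM]. The alternative between a Lyapunov function and an invariant measure is Sullivan's [Su]. Mourre estimates at low energy appear in [BH]. The Riemannian model for (2.6) is [BBR].

The main point here is that a single escape function, smooth across the characteristic set, handles both flows and all energies at once. We do not decide whether $P_c$ can differ from the identity on a non-trapping manifold. The usual way of excluding eigenvalues needs unique continuation, which can fail for sums of squares with a potential [Ba].

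### 2.3. Organization of the paper

Section 3 constructs the escape function. Section 4 turns it into an abstract resolvent estimate, and Section 5 proves Theorems 2.1–2.3. Appendix A collects subelliptic facts, and Appendix B gives examples.

### 2.4. Notation

- $\|\cdot\|$ is the norm of $L^2(M,\mu)$ or the corresponding operator norm.
- $\mathcal S$ is the space of smooth functions on $M$ which decay rapidly, with all derivatives, in the end.
- For a vector field $Z$, we put $\ell_Z(\xi)=\xi(Z)$. Our Poisson bracket satisfies $\{\ell_Z,\ell_Y\}=\ell_{[Z,Y]}$, and $H_a=\{a,\cdot\}$.
- A covector $\xi$ is described by $\lambda=\xi(T)$ and by $v\in\mathcal D$, where $g(v,\cdot)=\xi|_{\mathcal D}$. Thus $p=|v|^2$. The characteristic set is $\Sigma=\{v=0,\ \lambda\ne0\}$.
- $O_k$ denotes a homogeneous polynomial of degree $k$ in $v$, with smooth coefficients on $M$.

## 3. An escape function

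We first describe the Reeb flow $\phi_s$ at infinity.

**Lemma 3.1.** *The Reeb flow is complete, and a trapped Reeb orbit stays in a compact set for positive times. If no Reeb orbit is trapped, the conclusions of Theorem 2.3 hold.*

*Proof.* In the end, $T$ equals $F\partial_t$ plus a horizontal field of length $O(|\nabla_HF|)=o(\rho^{-1})$. Hence, for some $R$, we have $Tt\ge1/2$ and $|T\rho^2|\le2$ on $\{\rho\ge R\}$. This gives completeness.

An orbit that remains in $\{\rho\ge R\}$ tends to infinity. An excursion into this region which returns to $\{\rho=R\}$ lasts at most $4R^2$, so it stays in a fixed compact set. Therefore trapped orbits are bounded in the future. The same argument applies with time reversed.

Suppose that no orbit is trapped. Then none is bounded in the past, since its limit set would contain a trapped orbit. So $t\to\pm\infty$ along each orbit as $s\to\pm\infty$. Each orbit crosses the plane $\{t=-2R^2\}$, transversally and only upwards, hence exactly once. Thus

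$$\Psi(z,t)=\phi_{t+2R^2}(z,-2R^2)$$

is a diffeomorphism onto $M$. If $\alpha=\alpha_0$ on $\{\rho\ge R\}$, then $\Psi$ is the identity on $\{t\le-2R^2\}$. Both $\Psi^*\alpha$ and $\alpha_0$ are invariant under translations in $t$, so they agree everywhere. ∎

For real $f\in C^\infty(M)$, let $Z_f$ be the contact vector field with $\alpha(Z_f)=f$. Its flow preserves $\mathcal D$, and $\operatorname{Lie}_{Z_f}\alpha=(Tf)\alpha$. Note that $Z_1=T$, and that $\mathcal A$ is a contact vector field in the end.

**Lemma 3.2.** *There are quadratic forms $s_f,q_f$ on $\mathcal D$, given by linear differential operators applied to $f$, such that $s_f(Jv)=-s_f(v)$ and*

$$\{p,\ell_{Z_f}\}=(Tf)p+s_f(v),\qquad \{p,q_f\}=-\lambda s_f(v)+O_3.\tag{3.1}$$

*Proof.* Let $Y_j$ be a local orthonormal frame of $\mathcal D$, put $v_j=\ell_{Y_j}$, and write $Z=Z_f$. The fields $[Y_j,Z]$ are horizontal, so

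$$\{p,\ell_Z\}=2\sum_{j,k}v_jv_k\,g([Y_j,Z],Y_k)=(\operatorname{Lie}_Zg)(v,v).$$

On $\mathcal D$ we have $4g(v,w)=d\alpha(v,Jw)$ and $\operatorname{Lie}_Zd\alpha=(Tf)d\alpha$. Therefore $\operatorname{Lie}_Zg=(Tf)g+s$, where $s(v,w)=g(Jv,J'w)$ and $J'=\operatorname{Lie}_ZJ$. The form $s$ is symmetric. Since $J'$ anticommutes with $J$, it satisfies $s(Jv,Jw)=-s(v,w)$. Set $s_f(v)=s(v,v)$.

By (2.1), $\{v_j,v_k\}=-4\lambda g(JY_j,Y_k)+O_1$. Hence $\{p,v_k\}=-8\lambda(Jv)_k+O_2$. The derivative of $v\mapsto s(v,Jv)$ in the direction $Jv$ is $-2s(v,v)$. So $q_f(v)=-\frac1{16}s(v,Jv)$ satisfies (3.1). ∎

Fix $\vartheta\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and define

$$b_f=\ell_{Z_f}+\vartheta(p/\lambda^2)\frac{q_f}{\lambda},\qquad \mathfrak q_f=\lambda\ell_{Z_f}+q_f+fq_1.$$

Since $\{p,\lambda\}=s_1$ and $\ell_{Z_f}=f\lambda+O_1$, Lemma 3.2 gives, locally uniformly on $M$,

$$\{p,b_f\}=(Tf)p+O(|v|^3/|\lambda|)\quad\text{as }|v|/|\lambda|\to0,\tag{3.2}$$

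$$\{p,\mathfrak q_f\}=(Tf)\lambda p+O_3.\tag{3.3}$$

For $f=1$, all coefficients in these formulas are bounded on $M$, by (2.2). Thus $\dot\lambda=s_1(v)$ is bounded on $S$, and the geodesic flow is complete. Also $\mathfrak q_1=\lambda^2+2q_1$ has a bounded derivative along the flow. Along each trajectory in $S$ we therefore have

$$|\lambda(\tau)|\le C(1+|\tau|)^{1/2}.\tag{3.4}$$

Let $\mathcal I$ be the space of smooth functions on $T^*M\setminus0$ that vanish on $\Sigma$ together with their first derivatives. Call $b$ *admissible* if

$$b=\ell_{Z_f}+r,\qquad r\in\mathcal I\text{ real and positively homogeneous of degree one}.$$

Then $\{b,v_j\}=0$ on $\Sigma$. So $H_b$ is tangent to $\Sigma$ and preserves $\mathcal I$. In particular $\{p,b\}\in\mathcal I$.

An **escape function** is an admissible $b$ such that $b=\ell_{\mathcal A}$ for large $\rho$ and

$$\{p,b\}\ge c_0\,p\quad\text{for some }c_0>0.\tag{3.5}$$

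**Proposition 3.3.** *Suppose that no Reeb orbit is trapped. The following are equivalent.*

(a) *No geodesic is trapped.*

(b) *The geodesic flow on $S$ has no nonzero finite invariant measure.*

(c) *There is an escape function.*

*Proof.* Poincaré recurrence gives (a)⇒(b). It also shows that the Reeb flow has no nonzero finite invariant measure.

(b)⇒(c). Let $\widehat S$ be obtained from $S=\{|v|=1,\ \lambda\in\mathbb R\}$ by allowing $\lambda=\pm\infty$. It is a bundle over $M$ with compact fibres. For admissible $b$, Taylor's formula and homogeneity show that

$$\kappa_b=\{p,b\}/p$$

extends continuously from $S$ to $\widehat S$.

Choose a contact vector field $Z$ equal to $\mathcal A$ for large $\rho$, and put $b_\infty=\ell_Z$. In the end, $\{p,\ell_{\mathcal A}\}=\sum(2g^{jk}-\mathcal Ag^{jk})\ell_{X_j}\ell_{X_k}$. So $\kappa_{b_\infty}\to2$ as $\rho\to\infty$. Let $\mathcal B$ be the vector space of admissible functions that vanish for large $\rho$. We regard $\kappa_{b_\infty}$ and the $\kappa_b$, $b\in\mathcal B$, as continuous functions on the one-point compactification of $\widehat S$.

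If (c) fails, the affine space $\{\kappa_{b_\infty}+\kappa_b:b\in\mathcal B\}$ misses the open cone of strictly positive functions. By the Hahn–Banach and Riesz theorems, there is a probability measure $\nu$ with

$$\int\kappa_b\,d\nu=0\quad(b\in\mathcal B),\qquad \int\kappa_{b_\infty}\,d\nu\le0.$$

The second relation shows that $\nu$ is not concentrated at the added point. Hence $\nu(\widehat S)>0$.

Given a real $a\in C_c^\infty(S)$, its extension homogeneous of degree one belongs to $\mathcal B$. Hence $\int H_pa\,d\nu=0$. Thus $\nu|_S$ is invariant under the geodesic flow, and it vanishes by (b).

Next take $b=b_f$ with $f\in C_c^\infty(M)$. By (3.2), $\kappa_{b_f}=Tf$ on $\widehat S\setminus S$. The projection of $\nu|_{\widehat S}$ to $M$ is therefore a nonzero finite Reeb-invariant measure. This is a contradiction.

(c)⇒(a). Along a trajectory in $S$ we have $b\ge c_0\tau-C$. Whenever the geodesic lies in a given compact set, (3.4) gives $|b|\le C(1+|\lambda|)\le C'(1+\tau)^{1/2}$. This is impossible for large $\tau$. ∎

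## 4. An abstract uniform resolvent estimate

Throughout this section $b=\ell_Z+r$ is an escape function. We identify functions with half-densities by means of $\mu$, so that subprincipal symbols are defined.

Let $B_1$ be a symmetric classical pseudodifferential operator of order one, with compactly supported kernel, principal symbol $r$ and zero subprincipal symbol. It is obtained by Weyl quantization in charts. Put

$$B=\tfrac1{2i}(Z-Z^*)+B_1.$$

This operator preserves $\mathcal S$. It is also essentially self-adjoint on $C_c^\infty(M)$. Indeed, let $u,Bu\in L^2$. The commutators of $B$ with cutoffs $\chi(\rho/R)$ are uniformly bounded and supported where $\rho\simeq R$, so $u$ is a graph-norm limit of compactly supported functions. Friedrichs mollifiers then approximate these by smooth ones.

For $u\in D(B)$, write $[u]_B=\|u\|^{1/2}\|\langle B\rangle u\|^{1/2}$.

**Theorem 4.1.** *If there is an escape function, then $\mathcal H$ has finitely many eigenvalues, counted with multiplicity, and*

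$$|\langle(\mathcal H-\sigma)^{-1}P_cu,w\rangle|\le C|\sigma|^{-1}[u]_B[w]_B,\qquad u,w\in D(B),\ \sigma\in\mathbb C\setminus\mathbb R.\tag{4.1}$$

We use two results of Mourre theory. A self-adjoint operator $H\ge0$ is of class $C^k(B)$ if the first $k$ iterated commutators of $(H+1)^{-1}$ with $B$ extend to bounded operators. Let $I$ be a bounded open interval and $c>0$.

**(M1)** [ABG, Theorem 7.4.1]; see also [JP]. Suppose that $H$ is of class $C^2(B)$ and $\mathbf 1_I(H)[H,iB]\mathbf 1_I(H)\ge c\mathbf 1_I(H)$. Then $(H-\zeta)^{-1}$ is bounded from $(D(B),L^2)_{1/2,1}$ to its dual, uniformly for non-real $\zeta$ with real part in a compact subset of $I$. The norm of this interpolation space is at most $C[u]_B$.

**(M2)** [MW, Theorem 1.6]. Suppose that $H$ is of class $C^3(B)$ and that the same inequality holds up to a compact operator. Then eigenvectors with eigenvalue in $I$ belong to $D(B^2)$.

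*Proof of Theorem 4.1.*

*Step 1: the commutators.* On $\mathcal S$ define $D_0=\mathcal H$ and $D_{k+1}=[D_k,iB]$. Each $D_k$ is a symmetric, properly supported classical operator of order two, with principal symbol $d_k=(-H_b)^kp\in\mathcal I$. Its subprincipal symbol vanishes. This holds for $D_0$, and it passes to commutators because, in the Weyl calculus, the term following the Poisson bracket is two orders lower.

For large $\rho$, conjugation by $m^{1/2}$ turns $B$ into $-i(\mathcal A+d+1)$. Since $[X_j,\mathcal A]=X_j$, it turns $D_k$ into

$$-\sum_{j,l}X_j\,a_k^{jl}X_l+V_k,\qquad a_k^{jl}-2^k\delta_{jl}\in\mathcal O,\quad\rho^2V_k\in\mathcal O.\tag{4.2}$$

Here $a_{k+1}^{jl}=(2-\mathcal A)a_k^{jl}$ and $V_{k+1}=-\mathcal AV_k$. From (4.2) and $d_k\in\mathcal I$ we get $|d_k|\le C_kp$ on all of $T^*M\setminus0$.

*Step 2: form inequalities.* Let $P$ be a real linear combination of the $D_k$ with nonnegative principal symbol. We claim that $P\ge-\omega^2$ for a bounded function $\omega=o(\rho^{-1})$.

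Choose a finite smooth partition $\sum\chi_i^2=1$. Let $\chi_0$ equal $1$ near infinity and be supported where (4.2) holds. Let the other $\chi_i$ be compactly supported in charts. The difference

$$P-\sum\chi_iP\chi_i=\tfrac12\sum[\chi_i,[\chi_i,P]]$$

has order zero and a compactly supported kernel. By (4.2), $\chi_0P\chi_0$ is bounded below by a function which is $o(\rho^{-2})$.

For $i\ne0$, the Weyl symbol of $\chi_iP\chi_i$ is a nonnegative element of $S^2_{1,0}$ plus an element of $S^0_{1,0}$, because the subprincipal symbol vanishes. The Fefferman–Phong inequality says that such an operator is bounded below [FP]. So $\chi_iP\chi_i\ge-C\widetilde\chi_i^2$, where $\widetilde\chi_i$ is a cutoff equal to $1$ on $\operatorname{supp}\chi_i$. This proves the claim.

Apply the claim to $D_1-c_0D_0$ and to $C_kD_0\pm D_k$. With Lemma A.1(i) and (ii), we obtain

$$D_1\ge\mathcal H^{1/2}(c_0-K^*K)\mathcal H^{1/2},\qquad \pm D_k\le C_k'\mathcal H,\tag{4.3}$$

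where $K=\omega\mathcal H^{-1/2}$ is **compact**.

*Step 3: regularity, uniformly in the energy.* For $E>0$ let $R_E=(1+\mathcal H/E)^{-1}$. By Lemma A.1(iii), $R_E$ preserves the core $\mathcal S$ of $B$. On $\mathcal S$,

$$[R_E,iB]=-R_E\,(D_1/E)\,R_E.\tag{4.4}$$

The iterated commutators are linear combinations of products $R_E(D_{k_1}/E)R_E\cdots(D_{k_n}/E)R_E$. By (4.3) they are bounded, uniformly in $E$. Thus $\mathcal H/E$ is of class $C^k(B)$ for every $k$, with bounds independent of $E$. The same formulas give

$$\|\mathcal H^{1/2}R_E\|+\|\mathcal H^{1/2}[R_E,B]\|\le CE^{1/2}.\tag{4.5}$$

*Step 4: eigenvalues.* Zero is not an eigenvalue, by Lemma A.1(i). If $e$ is a normalized eigenvector, the virial theorem [ABG, Proposition 7.2.10] gives $\langle D_1e,e\rangle=0$. Then $\|Ke\|^2\ge c_0$ by (4.3). Since $K$ is compact, an orthonormal family of eigenvectors is finite.

Let $e_1,\dots,e_N$ be a maximal such family, with eigenvalues $\eta_l>0$. By (4.3) and (M2), $e_l\in D(B^2)$. In particular $[P_cu]_B\le C[u]_B$.

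Set $H_E=\mathcal HP_c/E$. Then

$$(H_E+1)^{-1}=R_E+\sum_l\frac{\eta_l}{\eta_l+E}\langle\cdot,e_l\rangle e_l.$$

So $H_E$ is of class $C^2(B)$, uniformly in $E$. The finite-rank terms contribute nothing to the commutator between vectors of $\operatorname{Ran}P_c$. On that subspace, $[H_E,iB]=D_1/E$ as a form.

*Step 5: one Mourre estimate for all energies.* Let $I_\delta=(1-2\delta,1+2\delta)$. We claim that

$$\sup_{E>0}\|K\mathbf 1_{I_\delta}(H_E)\|\to0\quad\text{as }\delta\to0.$$

Take $\delta_n\to0$ and $E_n$ converging in $[0,\infty]$. The projections $\mathbf 1_{I_{\delta_n}}(H_{E_n})=P_c\mathbf 1_{E_nI_{\delta_n}}(\mathcal H)$ tend strongly to zero. Compactness of $K$ proves the claim.

Fix $\delta<1/4$ so that the square of this supremum is at most $c_0/2$, and write $I=I_\delta$. By (4.3),

$$\mathbf 1_I(H_E)[H_E,iB]\mathbf 1_I(H_E)\ge\tfrac{c_0}4\mathbf 1_I(H_E)\qquad\text{for all }E>0.$$

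Now put $E_n=(1+\delta)^n$ and apply (M1) to the direct sums $\bigoplus_{n\in\mathbb Z}H_{E_n}$ and $\bigoplus_{n\in\mathbb Z}B$. The hypotheses hold because all bounds above are uniform. Testing on vectors in a single summand gives

$$|\langle(\mathcal HP_c-\sigma)^{-1}u,w\rangle|\le CE_n^{-1}[u]_B[w]_B,\qquad E_n\le\operatorname{Re}\sigma\le E_{n+1},$$

with $C$ independent of $n$. Replacing $u$ by $P_cu$, we obtain (4.1) when $|\operatorname{Im}\sigma|\le\operatorname{Re}\sigma$. For the remaining $\sigma$, use $\|(\mathcal H-\sigma)^{-1}\|\le\sqrt2/|\sigma|$. ∎

## 5. Proof of the main theorems

We first compare $B$ with the spatial weights.

**Lemma 5.1.** *If $\varphi\in L^2$ vanishes outside $\Omega_j$, then $R_E\varphi\in D(B)$ and*

$$[R_E\varphi]_B\le C\,2^jE^{1/2}\|\varphi\|,$$

*with $C$ independent of $j$ and $E$.*

*Proof.* Put $\theta_j=\min(1,2^j/\rho)$ and $x=2^jE^{1/2}$. The operators $R_E$ and $[R_E,B]$ are uniformly bounded. Combining this with (4.5) and Lemma A.1(i),

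$$\|\theta_jR_E\|+\|\theta_j[R_E,B]\|\le C\min(1,x).\tag{5.1}$$

We also have

$$\|Bu\|_{L^2(\Omega_j)}\le C\big(4^j\|\mathcal Hu\|+\|\theta_ju\|\big),\qquad u\in\mathcal S.\tag{5.2}$$

For bounded $j$, this follows from (A.1), since $B$ is properly supported and of order one. For large $j$, rescale by $\delta_{2^j}$. Then $B$ becomes a fixed vector field plus a bounded function, and $4^j\mathcal H$ converges in $C^\infty$ to the flat sublaplacian on annuli. So (A.1) applies with a uniform constant.

Use (5.2) with $u$ replaced by $R_Eu$, and recall that $\|\mathcal HR_E\|\le E$. Together with (5.1), this gives

$$\|R_EBu\|_{L^2(\Omega_j)}\le C\big(x^2+\min(1,x)\big)\|u\|.$$

By duality, $R_E\varphi\in D(B)$ and

$$\|R_E\varphi\|\le C\min(1,x)\|\varphi\|,\qquad \|\langle B\rangle R_E\varphi\|\le C\big(x^2+\min(1,x)\big)\|\varphi\|.$$

The product of the two bounds is at most $Cx^2\|\varphi\|^2$. ∎

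*Proof of Theorem 2.1.* Proposition 3.3 provides an escape function, so Theorem 4.1 applies. Estimate (4.1) excludes singular continuous spectrum, since $D(B)$ is dense. It also gives (2.5), because $[\varphi]_B\le C_U[\varphi]$ when $\varphi$ vanishes outside $U$.

For (2.4), put $E=|\sigma|$ and use the identity

$$(\mathcal H-\sigma)^{-1}=(\mathcal H+E)^{-1}+(\sigma+E)(\mathcal H+E)^{-2}+\frac{(\sigma+E)^2}{E^2}R_E(\mathcal H-\sigma)^{-1}R_E.$$

Let $\varphi_1,\varphi_2$ vanish outside $\Omega_j,\Omega_k$ respectively. By Lemma A.1(i) and duality, $\|(\mathcal H+E)^{-1/2}\varphi\|\le C\|\rho\varphi\|$. So the first two terms contribute at most $C2^{j+k}\|\varphi_1\|\|\varphi_2\|$ to $\langle(\mathcal H-\sigma)^{-1}P_c\varphi_1,\varphi_2\rangle$. By (4.1) and Lemma 5.1, the third contributes at most

$$CE^{-1}[R_E\varphi_1]_B[R_E\varphi_2]_B\le C2^{j+k}\|\varphi_1\|\|\varphi_2\|.$$

Summing over $j$ and taking the supremum over $k$ proves (2.4). ∎

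For the converse we use the local form of Kato's theorem [RS, Theorems XIII.25 and XIII.30]. For bounded $G$ and an interval $I$,

$$\int_{\mathbb R}\|Ge^{-i\tau\mathcal H}\mathbf 1_I(\mathcal H)u\|^2d\tau\le C\|u\|^2\sup_{\operatorname{Re}\sigma\in I,\ \operatorname{Im}\sigma\ne0}\|G(\mathcal H-\sigma)^{-1}G^*\|,\tag{5.3}$$

with an absolute constant $C$.

*Proof of Theorem 2.2(i).* By Lemma 3.1, the limit set $\Gamma$ of a trapped Reeb orbit is nonempty, compact and invariant. Fix an open set $U$ with $\Gamma\subset U\Subset M$, and $\chi\in C_c^\infty(M;[0,1])$ equal to $1$ on $U$. We construct solutions that stay in $\operatorname{supp}\chi$ for a time of order $\log(1/h)$.

*Step 1: an almost invariant cutoff.* Let $L\ge1$. For a suitable $C_1$, points within distance $e^{-C_1L}$ of $\Gamma$ remain in $U$ under $\phi_s$ for $|s|\le L$. Choose $f_0$ supported in this neighbourhood, with $0\le f_0\le1$, $f_0=1$ on $\Gamma$, and $\|f_0\|_{C^k}\le e^{C_k'L}$. Put

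$$f=\frac1{2L}\int_{-L}^Lf_0\circ\phi_s\,ds.$$

Gronwall's inequality bounds the derivatives of the flow. We obtain $f\in C_c^\infty(U)$ with

$$0\le f\le1,\qquad f=1\text{ on }\Gamma,\qquad |Tf|\le L^{-1},\qquad \|f\|_{C^k}\le e^{C_k''L}.$$

Only a fixed number $k$ of derivatives of $f$ enters below. We take $L=\varepsilon\log(1/h)$, with $\varepsilon$ so small that $\|f\|_{C^k}\le h^{-1/2}$.

*Step 2: the solution.* Choose Darboux coordinates centred at a point of $\Gamma$, in which $\alpha=\alpha_0$ and hence $T=\partial_t$. For a fixed $0\ne\psi\in C_c^\infty(\mathbb H^d)$, set

$$u_h=h^{-d-1}\psi\circ\delta_{1/h},\qquad u(\tau)=e^{-i\tau\mathcal H}u_h.$$

Then $\|\mathcal H^lu(\tau)\|=\|\mathcal H^lu_h\|\le C_lh^{-2l}$ for $l\ge0$. Hence $\|\nabla_Hu(\tau)\|\le Ch^{-1}$. By (A.1), an operator of horizontal order $2l$ applied to $u(\tau)$ is $O(h^{-2l})$ in $L^2_{\rm loc}$, uniformly in $\tau$. Since $f=1+O(h^{1/2})$ on the support of $u_h$,

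$$h^4\int f|Tu_h|^2d\mu\to a_0>0.\tag{5.4}$$

*Step 3: an almost conserved quantity.* Let $Y=Z_f-fT$, which is horizontal. Using a fixed partition of unity and local horizontal frames $Y_j$, form the real symmetric differential operator

$$Q=T^*fT+\tfrac12(T^*Y+Y^*T)+\sum Y_j^*a_{jl}Y_l$$

with principal symbol $\mathfrak q_f$. By Steps 1 and 2,

$$h^4\langle Qu,u\rangle=h^4\int f|Tu|^2d\mu+O(h^{1/2}).\tag{5.5}$$

Put $P_0=\mathcal H\,(Tf)\,T$. By (3.3), there is a real operator $P_1$, a sum of products of three horizontal fields, such that

$$P_2=[\mathcal H,Q]+\tfrac12(P_0-P_0^*)+\tfrac12(P_1-P_1^*)$$

has order at most two. Since $P_2$ is real and antisymmetric, its order is in fact at most one. The coefficients of $P_1$ and $P_2$ are supported in $U$ and controlled by $\|f\|_{C^k}$. After one integration by parts in $P_1$, we find

$$|\langle P_1u,u\rangle|+|\langle P_2u,u\rangle|\le Ch^{-1/2}h^{-3},\qquad |\langle P_0u,u\rangle|=|\langle(Tf)Tu,\mathcal Hu\rangle|\le CL^{-1}h^{-4}.$$

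Therefore

$$\Big|\frac d{d\tau}h^4\langle Qu,u\rangle\Big|\le CL^{-1}+Ch^{1/2}.$$

With (5.4) and (5.5), this yields $h^4\int f|Tu(\tau)|^2d\mu\ge a_0/2$ for $|\tau|\le c_1L$ and small $h$. For these times,

$$a_0/2\le h^4\|T(\chi u)\|^2\le h^4\|\chi u\|\,\|T^*T(\chi u)\|\le C\|\chi u\|.$$

Thus $\|\chi u(\tau)\|\ge c_2>0$ for $|\tau|\le c_1L$.

*Step 4: conclusion.* Let $I=[E_0,\Lambda h^{-2}]$. The part of $u_h$ with energy above $\Lambda h^{-2}$ has norm $O(\Lambda^{-1})$. The part with energy below $E_0$ tends to zero, because $u_h=\chi u_h\rightharpoonup0$ and $\mathbf 1_{[0,E_0)}(\mathcal H)\chi$ is compact.

For a large fixed $\Lambda$ and small $h$, we conclude that

$$\|\chi e^{-i\tau\mathcal H}\mathbf 1_I(\mathcal H)u_h\|\ge c_2/2,\qquad |\tau|\le c_1\varepsilon\log(1/h).$$

Now (5.3) gives (2.6) with $E=\Lambda h^{-2}$. ∎

*Proof of Theorem 2.2(ii).* Let $a\in C_c^\infty(T^*M)$ be real. Let $G_h$ be a semiclassical quantization of $a$ with kernel supported in $U\times U$, for some $U\Subset M$. Then $[G_h^*\varphi]\le Ch^{-1/2}\|\varphi\|$. The hypothesis gives, for small $h$,

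$$\|G_h(\mathcal H-\sigma)^{-1}G_h^*\|\le Ch\qquad\text{for }\operatorname{Re}\sigma\in I_h:=[h^{-2}/2,\infty).$$

By (5.3) and a change of the time variable,

$$\int_{\mathbb R}\|G_he^{-ih\tau\mathcal H}\mathbf 1_{I_h}(\mathcal H)u\|^2d\tau\le C_a\|u\|^2.$$

Let $\gamma$ be a trajectory in $S$, and let $u_h$ be a normalized, compactly supported coherent state at $\gamma(0)$. Then $\|(h^2\mathcal H-1)u_h\|\to0$, so $\|\mathbf 1_{I_h}(\mathcal H)u_h-u_h\|\to0$.

Egorov's theorem gives $\|G_he^{-ih\tau\mathcal H}u_h\|\to|a(\gamma(\tau))|$ for each $\tau$. No ellipticity is needed for this. The flow is complete, so compactly supported symbols remain compactly supported when transported, and the commutator error is $O(h)$ on bounded time intervals. Fatou's lemma yields

$$\int_{\mathbb R}|a(\gamma(\tau))|^2d\tau\le C_a,$$

with $C_a$ independent of $\gamma$.

If $\nu$ is a finite invariant measure on $S$, averaging over $[0,\tau_0]$ gives $\int a^2d\nu\le C_a\nu(S)/\tau_0$ for every $\tau_0$. Hence $\nu=0$. By Proposition 3.3, no geodesic is trapped.

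For the last assertion of the theorem, suppose that the conclusions of Theorem 2.1 hold. There are finitely many eigenvalues, so $\|(\mathcal H-\sigma)^{-1}(1-P_c)\|\le C/|\sigma|$ for large $\operatorname{Re}\sigma$. There we may drop $P_c$ from (2.4) and (2.5), and apply (i) and then (ii). ∎

*Proof of Theorem 2.3.* By Theorem 2.2(i), no Reeb orbit is trapped. Apply Lemma 3.1. ∎

## Appendix A. Subelliptic estimates

A differential operator has *horizontal order* at most $k$ if it is locally a sum of products of at most $k$ horizontal fields, with smooth coefficients. Every vector field has horizontal order at most two.

Let $U\Subset U'\Subset M$ be open. For $P$ of horizontal order at most $2k$, the estimate of Rothschild and Stein [RoSt] reads

$$\|Pu\|_{L^2(U)}\le C\sum_{l=0}^k\|\mathcal H^lu\|_{L^2(U')}.\tag{A.1}$$

The constant is stable under $C^\infty$-small changes of $g,\mu,V$ with $\mathcal D$ fixed, since these change $\mathcal H$ by a small operator of horizontal order two.

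We also use two standard facts. Functions bounded in $L^2(U')$ together with their horizontal gradients form a precompact set in $L^2(U)$. If $U'$ is connected, Jerison's Poincaré inequality [Je] gives $\inf_c\|u-c\|_{L^2(U)}\le C\|\nabla_Hu\|_{L^2(U')}$.

**Lemma A.1.**

(i) $\|\rho^{-1}u\|\lesssim\|\nabla_Hu\|\simeq\|\mathcal H^{1/2}u\|$.

(ii) *If $\omega$ is bounded and $\omega=o(\rho^{-1})$, then $\omega\mathcal H^{-1/2}$ extends to a compact operator.*

(iii) $(\mathcal H+E)^{-1}\mathcal S\subset\mathcal S$ *for $E>0$.*

*Proof.* (i) Let $u\in C_c^\infty(M)$, let $c_j$ be its mean on $\Omega_j$, and let $\beta_j$ be the $L^2$ norm of $\nabla_Hu$ on $\bigcup_{|k-j|\le2}\Omega_k$. We have $\mu(\Omega_j)\simeq2^{j(2d+2)}$. The rescaled Poincaré inequality gives

$$2^{-j}\|u\|_{L^2(\Omega_j)}\le C(2^{jd}|c_j|+\beta_j),\qquad 2^{jd}|c_j|\le2^{-d}\,2^{(j+1)d}|c_{j+1}|+C\beta_j.$$

The second inequality bounds the $\ell^2$ norm of $(2^{jd}c_j)$ by that of $(\beta_j)$. The first then gives $\|\rho^{-1}u\|\lesssim\|\nabla_Hu\|$. The equivalence of the forms follows from this, from $|V|\le C\rho^{-2}$, and from (2.3).

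(ii) The operator $\mathbf 1_{\rho\le R}\,\omega\mathcal H^{-1/2}$ is compact, by (i) and local compactness. The remainder tends to zero in norm as $R\to\infty$, by (i).

(iii) Let $(\mathcal H+E)u=\varphi\in\mathcal S$ and $w=\min(\rho,R)^k$. Pairing the equation with $w^2u$ gives

$$E\|wu\|^2\le\|w\varphi\|\|wu\|+C_k\|\rho^{k-1}u\|^2.$$

Letting $R\to\infty$ and arguing by induction, $\rho^ku\in L^2$ for all $k$. The equation gives the same for each $\mathcal H^lu$. Now apply (A.1) on left translates of a unit ball, where the constants are uniform by (2.2), and use Sobolev embedding. ∎

## Appendix B. Examples

In B.1 and B.2 we take $M=\mathbb H^d$ with Lebesgue measure, $\alpha=F^{-1}\alpha_0$ and $\mathcal H=-\sum X_jFX_j$. Here $F>0$ is smooth and equals $1$ outside a compact set. Then

$$\{p,\ell_{\mathcal A}\}=\kappa p,\qquad \kappa=2-\mathcal AF/F.$$

**B.1. Large non-trapping perturbations.** Suppose that $\mathcal AF<2F$ everywhere. Then $\kappa\ge c_0>0$, and $\ell_{\mathcal A}$ is an escape function. Averaging (3.1) over $v$ and $Jv$ gives $T(\alpha(\mathcal A))=\kappa\ge c_0$, so no Reeb orbit is trapped. By Proposition 3.3, $M$ is non-trapping. Moreover $D_1=-\sum X_j\kappa FX_j\ge c_0\mathcal H$, so the virial theorem excludes eigenvalues. Theorems 2.1 and 2.6 thus hold with $P_c=1$, and no bound on the size of $F$ is needed.

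**B.2. A closed Reeb orbit with no trapped geodesic.** Choose a smooth $G>0$ with $G(r)=r^{-2}$ outside $[1/2,2]$, $G'(1)=0$, and $G'(r)<0$ for $r\ne1$. With $z_1=(x_1,y_1)$, put

$$\eta=|z_1|^4/\varrho^4,\qquad F=1-\eta+\eta\,\varrho^2G(\varrho).$$

Then $\kappa F=2(1-\eta)-\eta\varrho^3G'(\varrho)\ge0$. This vanishes exactly on the circle $\Gamma=\{\eta=1,\ \varrho=1\}$.

The Reeb field of $F^{-1}\alpha_0$ is the contact field with $\alpha_0$-Hamiltonian $F$, and its value at a point depends only on the $1$-jet of $F$. Along $\Gamma$, this jet is that of $G(1)|z_1|^2$. The rotation $\Theta=x_1\partial_{y_1}-y_1\partial_{x_1}$ is the contact field with $\alpha_0$-Hamiltonian $2|z_1|^2$. Hence $T=\frac12G(1)\Theta$ on $\Gamma$, and $\Gamma$ is a closed Reeb orbit.

Suppose that some geodesic $c(\tau)$ is trapped, so that it lies in a compact set at times $\tau_n\to\infty$. Since $\frac d{d\tau}\ell_{\mathcal A}=\kappa$, estimate (3.4) gives

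$$\int_0^{\tau_n}\kappa(c(\tau))\,d\tau=O(\tau_n^{1/2}).$$

So the geodesic visits any small fixed neighbourhood of $\Gamma$ at arbitrarily late times.

By rotational symmetry, $\ell_\Theta=\alpha(\Theta)\lambda+O_1$ is conserved. Near $\Gamma$ we have $\alpha(\Theta)\neq0$, so $\lambda$ and $\ell_{\mathcal A}$ are bounded during these visits. Since $\ell_{\mathcal A}$ is nondecreasing, it follows that $\int_0^\infty\kappa(c(\tau))\,d\tau<\infty$. The integrand is uniformly continuous, so $c(\tau)$ approaches $\Gamma$. Then $\lambda$ stays bounded, and a limiting trajectory is a geodesic contained in $\Gamma$. This is impossible, because $\Gamma$ is transverse to $\mathcal D$.

Thus every geodesic escapes, and yet the lower bound (2.6) holds.

**B.3. A closed geodesic with no trapped Reeb orbit.** In $\mathbb H^1$, keep the form $\alpha_0$ and choose a Legendrian knot. By the strict Legendrian neighbourhood theorem [Ge], there are coordinates near the knot in which $\alpha_0=dt-4y\,d\theta$ and the knot is $\{y=t=0\}$. Choose a compatible metric equal to $d\theta^2+dy^2$ near the knot and standard at infinity. The knot is then a closed geodesic, while the Reeb flow is unchanged.

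## References

[ABG] W. Amrein, A. Boutet de Monvel, V. Georgescu, *$C_0$-groups, commutator methods and spectral theory of $N$-body Hamiltonians*, Birkhäuser, 1996.

[AH] S. Agmon, L. Hörmander, Asymptotic properties of solutions of differential equations with simple characteristics, *J. Analyse Math.* 30 (1976).

[AR] V. Arnaiz, G. Rivière, Quantum limits of perturbed sub-Riemannian contact Laplacians in dimension 3, arXiv:2306.10757.

[Ba] H. Bahouri, Non prolongement unique des solutions d'opérateurs "somme de carrés", *Ann. Inst. Fourier* 36 (1986).

[BBR] J.-F. Bony, N. Burq, T. Ramond, Minoration de la résolvante dans le cas captif, *C. R. Math.* 348 (2010).

[BGX] H. Bahouri, P. Gérard, C.-J. Xu, Espaces de Besov et estimations de Strichartz généralisées sur le groupe de Heisenberg, *J. Anal. Math.* 82 (2000).

[BH] J.-F. Bony, D. Häfner, The semilinear wave equation on asymptotically Euclidean manifolds, *Comm. PDE* 35 (2010).

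[BS] N. Burq, C. Sun, Time optimal observability for Grushin Schrödinger equation, *Anal. PDE* 15 (2022).

[CHT] Y. Colin de Verdière, L. Hillairet, E. Trélat, Spectral asymptotics for sub-Riemannian Laplacians, I, *Duke Math. J.* 167 (2018).

[DA] P. D'Ancona, Kato smoothing and Strichartz estimates for wave equations with magnetic potentials, *Comm. Math. Phys.* 335 (2015).

[Do] S. Doi, Smoothing effects of Schrödinger evolution groups on Riemannian manifolds, *Duke Math. J.* 82 (1996).

[EH] Y. Eliashberg, H. Hofer, A Hamiltonian characterization of the three-ball, *Differential Integral Equations* 7 (1994).

[FL] C. Fermanian Kammerer, C. Letrouit, Observability and controllability for the Schrödinger equation on quotients of groups of Heisenberg type, arXiv:2009.13877.

[FMRS1] L. Fanelli, H. Mizutani, L. Roncal, N. M. Schiavone, Non-existence of radial eigenfunctions for the perturbed Heisenberg sublaplacian, arXiv:2310.18050.

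[FMRS2] L. Fanelli, H. Mizutani, L. Roncal, N. M. Schiavone, Uniform resolvent estimates, smoothing effects and spectral stability for the Heisenberg sublaplacian, arXiv:2409.11943.

[FP] C. Fefferman, D. H. Phong, On positivity of pseudo-differential operators, *Proc. Nat. Acad. Sci. USA* 75 (1978).

[Ge] H. Geiges, *An introduction to contact topology*, Cambridge University Press, 2008.

[GM] C. Gérard, A. Martinez, Principe d'absorption limite pour des opérateurs de Schrödinger à longue portée, *C. R. Acad. Sci. Paris* 306 (1988).

[GRZ] H. Geiges, N. Röttgen, K. Zehmisch, Trapped Reeb orbits do not imply periodic ones, *Invent. Math.* 198 (2014).

[Je] D. Jerison, The Poincaré inequality for vector fields satisfying Hörmander's condition, *Duke Math. J.* 53 (1986).

[JP] A. Jensen, P. Perry, Commutator methods and Besov space estimates for Schrödinger operators, *J. Operator Theory* 14 (1985).

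[Ka] T. Kato, Wave operators and similarity for some non-selfadjoint operators, *Math. Ann.* 162 (1966).

[KY] T. Kato, K. Yajima, Some examples of smooth operators and the associated smoothing effect, *Rev. Math. Phys.* 1 (1989).

[Ma] M. Măntoiu, Resolvent estimates and smoothing for homogeneous partial differential operators on graded Lie groups.

[Me] R. Melrose, The wave equation for a hypoelliptic operator with symplectic characteristics of codimension two, *J. Analyse Math.* 44 (1984/85).

[MW] J. S. Møller, M. Westrich, Regularity of eigenstates in regular Mourre theory, *J. Funct. Anal.* 260 (2011); arXiv:1006.0410.

[NZ] S. Nonnenmacher, M. Zworski, Quantum decay rates in chaotic scattering, *Acta Math.* 203 (2009).

[RoSt] L. P. Rothschild, E. M. Stein, Hypoelliptic differential operators and nilpotent groups, *Acta Math.* 137 (1976).

[RS] M. Reed, B. Simon, *Methods of modern mathematical physics IV*, Academic Press, 1978.

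[Su] D. Sullivan, Cycles for the dynamical study of foliated manifolds and complex manifolds, *Invent. Math.* 36 (1976).

[Wa] X. P. Wang, Time-decay of scattering solutions and classical trajectories, *Ann. Inst. H. Poincaré Phys. Théor.* 47 (1987).
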